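\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\nph}{\varphi}
\newcommand{\ip}[2]{\left\langle #1 , #2\right\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[Local Herz-Schur multipliers and cocompact lattices]{Local Herz-Schur multipliers and failure of the approximation property for cocompact lattices}
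\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced $C^*$-algebra and the Fourier algebra of a product of two higher rank lattices fail Grothendieck's approximation property. The lattices may be cocompact; in particular, rapid decay does not imply the approximation property. The same failure is shown to occur for every lattice in an orthogonal or symplectic Lie group of real rank at least six, and for all but one family of lattices in simple Lie groups of real rank at least nine. The proof averages bounded maps, which need not be completely bounded, into a finite dimensional version of Herz-Schur multipliers.
\end{abstract}

\subjclass[2020]{Primary: 46B28, 22D25, Secondary: 22E40, 43A22, 46L55}

\keywords{approximation property; Herz-Schur multipliers; cocompact lattices; rapid decay; crossed products}

\maketitle

\section{Introduction}

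\noindent
A Banach space has the \emph{approximation property} if its identity operator is a limit of finite rank operators, uniformly on compact sets. The notion was developed by Grothendieck \cite{Gro}; Enflo \cite{Enflo} constructed the first space without it, and Szankowski \cite{Sza} showed that $\cl B(\ell^2)$ is another. For the reduced $C^*$-algebras of discrete groups the subject begins with Haagerup's theorem \cite{H79} that $C^*_r(\mathbb F_2)$ has the metric approximation property. His proof combines the inequality now known as \emph{rapid decay} with the conditional negative definiteness of the word length, and it applies to any group with these two features \cite{JV,BN}.

Most of the later work concerns completely bounded maps. A completely bounded map on $C^*_r(\Gamma)$ can be averaged into a Herz-Schur multiplier of $\Gamma$, so that the operator space approximation properties of $C^*_r(\Gamma)$ become properties of the group \cite{H16,HK}. McKee, Skalski, Todorov and Turowska \cite{MSTT} carried this principle over to completely positive approximations of crossed products. For lattices in semisimple Lie groups the resulting picture is complete: $C^*_r(\Gamma)$ has the completely bounded approximation property if all simple factors have real rank at most one \cite{CH}, and otherwise, by the theorems of Lafforgue and de la Salle \cite{LdlS} and of Haagerup and de Laat \cite{HL}, it does not even have the operator approximation property.

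The averaging argument breaks down for maps that are only bounded, and these theorems give no information on Grothendieck's original property. The question, usually asked for $\SL_3(\Z)$, is recorded as open in \cite{dlS22,dlS26}. Cocompact lattices present a difficulty of their own. They contain no unipotent elements and their amenable subgroups are virtually abelian. Some of them are known to have rapid decay \cite{Laf00}, in which case the span in $C^*_r(\Gamma)$ of a ball of radius $r$ is a Hilbert space up to a factor polynomial in $r$. They thus share with free groups the analytic half of Haagerup's argument.

In this paper we show that the approximation property nevertheless fails for a large class of cocompact lattices. By a \emph{higher rank lattice} we will mean a lattice in a connected linear semisimple Lie group that has a simple factor of real rank at least two. Our main result, Theorem \ref{th_main} together with Corollary \ref{c_spaces}, states that if a discrete group $\Gamma$ contains the product of two higher rank lattices then $C^*_r(\Gamma)$ fails the approximation property. So do the Fourier algebra of $\Gamma$, its non-commutative $L^p$-spaces for large $p$, and all reduced crossed products of unital $C^*$-algebras with a $\Gamma$-invariant state. We draw three conclusions. First, rapid decay does not imply the approximation property (Corollary \ref{c_rd}). Second, for any lattice $\Gamma$ in a connected linear semisimple Lie group, the Banach space $C^*_r(\Gamma)\otimes C^*_r(\Gamma)$ has the approximation property precisely when all simple factors have real rank at most one (Theorem \ref{th_square}). Third, no tensor square is needed in large rank: $C^*_r(\Gamma)$ fails the approximation property for \emph{every} lattice in an orthogonal or symplectic group of real rank at least six, and for every lattice in a simple Lie group of real rank at least nine, with the possible exception of one family defined by division algebras (Theorem \ref{th_single}). That family, and lattices in groups of small rank such as $\SL_3(\R)$, are not settled here.

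Rapid decay still leaves room for matrices whose size is polynomial in the word length, and the point of the proof is that these suffice. We use a free subgroup of one lattice to average a bounded map into a function on the other lattice which behaves like a Herz-Schur multiplier on $N\times N$ matrices. We then show that such functions are rigid, up to an error $N^{-1/64}$, \emph{on arbitrarily large scales}. This allows the two lattices to exchange roles infinitely often, at a summable cost.

Several ingredients come from earlier work. The telescoping sequence of traces is Enflo's. The idea of escaping to infinity through estimates on amenable subgroups is due to Lafforgue \cite{Laf08}, and was applied to multipliers in \cite{LdlS,HL}; our rigidity statement is a quantitative, finite dimensional form of property (T$^*$) of Haagerup, Knudby and de Laat \cite{HKL}. The use of convolution products of measures on root subgroups, altered one nilpotent subgroup at a time, is taken from Oppenheim \cite{Opp} and de Laat and de la Salle \cite{LS}. The estimate in the free group is of the kind found in \cite{H79,HP}, and the correcting measure in Proposition \ref{p_nil} is a standard device of the circle method.

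The paper is organised as follows. In Section 2 we introduce local Herz-Schur multipliers, show how they arise from bounded maps, and estimate them on a nilpotent group. Section 3 constructs almost invariant measures on simple Lie groups, and Section 4 transfers them to lattices. The main results are proved in Section 5.

We write $\otimes$ for the minimal tensor product of $C^*$-algebras and $\hat\otimes$ for the projective tensor product of Banach spaces. For a discrete group $\Gamma$, with identity $e$, we let $\lambda$ be the left regular representation and $\tau$ the canonical trace on the group von Neumann algebra. The associated non-commutative $L^p$-spaces are denoted by $L^p(\widehat\Gamma)$; thus $L^\infty(\widehat\Gamma)$ is the von Neumann algebra and $L^1(\widehat\Gamma)$ is the Fourier algebra $A(\Gamma)$. All measures other than Haar measures are finite. We write $\|\mu\|$ for the total variation norm of $\mu$, $\check\mu$ for its image under inversion, and $\ip{\mu}{\nph}=\int\nph\,d\mu$. Finally, $\be(\theta)=\ee^{2\pi{\rm i}\theta}$ for $\theta\in\TT=\R/\Z$, and $\|\theta\|_\TT$ is the distance from $\theta$ to $0$.


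\section{Local Herz-Schur multipliers}\label{s_local}

\begin{definition}\label{d_local}
Let $G$ be a locally compact group and $N\in\NN$. We denote by $\fr S_N(G)$ the set of continuous functions $\nph:G\to\CC$ such that
\[
 \Big|\sum_{i,j=1}^N c_{i,j}\,\xi_i\,\eta_j\,\nph(y_i^{-1}z_j)\Big|\leq\|c\|\,\|\xi\|_2\,\|\eta\|_2
\]
for all $y_1,\dots,y_N,z_1,\dots,z_N\in G$, $c\in M_N(\CC)$ and $\xi,\eta\in\CC^N$. Its elements will be called \emph{$N$-local Herz-Schur multipliers}. For a measure $\mu$ on $G$, we set
\[
 \|\mu\|_{[N]}=\sup\{|\ip{\mu}{\nph}| : \nph\in\fr S_N(G)\}.
\]
\end{definition}

The sets $\fr S_N(G)$ decrease to the unit ball of the space of Herz-Schur multipliers. They consist of functions bounded by $1$, and they are invariant under two-sided translations and under inversion. Therefore
\begin{equation}\label{eq_basic}
 \|\mu\|_{[N+1]}\leq\|\mu\|_{[N]}\leq\|\mu\|,\qquad
 \|\mu_1*\mu*\mu_2\|_{[N]}\leq\|\mu_1\|\,\|\mu\|_{[N]}\,\|\mu_2\|,\qquad
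 \|\check\mu\|_{[N]}=\|\mu\|_{[N]}.
\end{equation}
Moreover, taking the image of a measure under a continuous homomorphism does not increase $\|\cdot\|_{[N]}$. We will use these facts without further comment.

Let $\Gamma$ be a discrete group, $2\leq p\leq\infty$ and $1/p+1/q=1$. To a bounded linear map $T:C^*_r(\Gamma)\to L^p(\widehat\Gamma)$ we associate the bounded function
\[
 \nph_T(g)=\tau\big(T(\lambda(g))\lambda(g)^*\big),\quad g\in\Gamma .
\]
We say that $(s_1,s_2)$ is a \emph{free pair} if $s_1$ and $s_2$ freely generate a free group. Given a free pair and $N\in\NN$, let $k(l)=N^{-2}\,|\{(l_1,l_2)\in\{1,\dots,N\}^2 : l_1+l_2=l\}|$ and define a probability measure by
\[
 \omega_N(s_1,s_2)=\frac{1}{N^2\|k\|_2^2}\sum_{i,j=1}^N\sum_{l=2}^{2N}k(l)^2\,\delta_{s_1^is_2^ls_1^j}.
\]
Note that $\|k\|_2^2\geq 1/(2N)$, by the Cauchy-Schwarz inequality. The next proposition is our substitute for the averaging of completely bounded maps.

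\begin{proposition}\label{p_amp}
Suppose that $\Gamma$ contains a direct product $\Gamma_1\times\Gamma_2$. Let $(s_1,s_2)$ be a free pair in $\Gamma_2$, $\mu$ a probability measure on $\Gamma_2$, and $\nu=\omega_N(s_1,s_2)*\mu$. Then
\[
 |\ip{f\times\nu}{\nph_T}|\leq 16\,N^{1/p}\,\|T\|\,\|f\|_{[N]}
\]
for all $f\in\ell^1(\Gamma_1)$ and all bounded linear maps $T:C^*_r(\Gamma)\to L^p(\widehat\Gamma)$.
\end{proposition}
\begin{proof}
For $h\in\Gamma_2$, the function $\nph_T(\cdot\,h)$ is associated with the map $x\mapsto T(x\lambda(h))\lambda(h)^*$, which has the same norm as $T$. We may thus assume that $\nu=\omega_N(s_1,s_2)$. It suffices to show that the function $\Phi(g)=\sum_h\nu(h)\nph_T(gh)$, $g\in\Gamma_1$, belongs to $16N^{1/p}\|T\|\,\fr S_N(\Gamma_1)$.

For $\theta\in\TT$, let $Q_\theta=\frac1N\sum_{l=1}^N\be(l\theta)\lambda(s_2^l)$. We claim that
\begin{equation}\label{eq_row}
 \Big\|\sum_{i=1}^N\lambda(s_1^i)Q_\theta Q_\theta^*\lambda(s_1^{-i})\Big\|\leq4
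 \quad\mbox{and}\quad
 \Big\|\sum_{j=1}^N\lambda(s_1^{-j})Q_\theta^*Q_\theta\lambda(s_1^{j})\Big\|\leq4 .
\end{equation}
These norms can be computed on $\ell^2(\langle s_1,s_2\rangle)$. Let $P$ be the projection onto the closed span of the reduced words that begin with a non-zero power of $s_2$. The operator $Q_\theta$ preserves the subspace spanned by each right coset of $\langle s_2\rangle$, and on such a subspace $I-P$ is the projection onto a single basis vector. Hence $\|(I-P)Q_\theta\|=\|Q_\theta\|_2=N^{-1/2}$. Since the operators $\lambda(s_1^i)P$ have orthogonal ranges, for all vectors $\zeta_1,\dots,\zeta_N$ we have
\[
 \Big\|\sum_i\lambda(s_1^i)Q_\theta\zeta_i\Big\|\leq\Big(\sum_i\|\zeta_i\|^2\Big)^{1/2}+N^{-1/2}\sum_i\|\zeta_i\|\leq2\Big(\sum_i\|\zeta_i\|^2\Big)^{1/2}.
\]
This is the first inequality in \eqref{eq_row}. The second follows from it, applied to $(s_1^{-1},s_2^{-1})$ and $-\theta$.

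Fix $y_i,z_j\in\Gamma_1$, $c$, $\xi$ and $\eta$ as in Definition \ref{d_local}. Choose, independently and uniformly at random, $\theta\in\TT$, signs $\epsilon_i,\epsilon_j'$, and permutations $\pi,\pi'$ of $\{1,\dots,N\}$. Set
\[
 A_i=\epsilon_i\lambda\big(y_i^{-1}s_1^{\pi(i)}\big)Q_\theta,\qquad B_j=\epsilon'_jQ_\theta\lambda\big(s_1^{\pi'(j)}z_j\big),
\]
and
\[
 x=\sum_{i,j}c_{i,j}A_iB_j,\qquad v_1=\sqrt N\sum_i\overline{\xi_i}A_i,\qquad v_2=\sqrt N\sum_j\overline{\eta_j}B_j .
\]
As $\Gamma_1$ commutes with $\Gamma_2$, \eqref{eq_row} shows that the row $(A_i)_i$ and the column $(B_j)_j$ have norm at most $2$. Thus $\|x\|\leq4\|c\|$ and $\|v_1\|_\infty\leq2\sqrt N\|\xi\|_2$. The $A_i$ are mutually orthogonal in $L^2(\widehat\Gamma)$, so $\|v_1\|_2=\|\xi\|_2$, and hence
\[
 \|v_1\|_{2q}\leq\|v_1\|_2^{1/q}\|v_1\|_\infty^{1/p}\leq(2\sqrt N)^{1/p}\|\xi\|_2 .
\]
A similar bound holds for $v_2$. By H\"older's inequality,
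\[
 |\tau(T(x)(v_1v_2)^*)|\leq4(4N)^{1/p}\|T\|\,\|c\|\,\|\xi\|_2\|\eta\|_2 .
\]
On the other hand,
\[
 A_iB_j=\epsilon_i\epsilon_j'\sum_lk(l)\be(l\theta)\lambda\big(y_i^{-1}z_j\,s_1^{\pi(i)}s_2^ls_1^{\pi'(j)}\big).
\]
Averaging over the signs and over $\theta$ removes the off-diagonal terms of $\tau(T(x)(v_1v_2)^*)$. Averaging also over the permutations, we obtain
\[
 \mathbb E\,\tau(T(x)(v_1v_2)^*)=N\|k\|_2^2\sum_{i,j}c_{i,j}\xi_i\eta_j\Phi(y_i^{-1}z_j).
\]
Since $N\|k\|_2^2\geq1/2$ and $4^{1/p}\leq2$, the proof is complete.
\end{proof}

In order to use Proposition \ref{p_amp}, we need measures for which $\|\cdot\|_{[N]}$ is small. They will all be derived from one measure on the nilpotent group $\Lambda=\Z^3\rtimes\Z$, generated by commuting elements $x,z,w$ and an element $y$ such that
\begin{equation}\label{eq_Lambda}
 y^kxy^{-k}=xz^kw^{k^2},\qquad y^kzy^{-k}=zw^{2k},\qquad yw=wy\qquad(k\in\Z).
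\end{equation}
For $g\in\Lambda$, write $u_M(g)=\frac1M\sum_{k=1}^M\delta_{g^k}$. For an integer $D\geq2$, let $\cl F_D\subseteq\TT$ be the set of rational points with denominator at most $D$, and set
\begin{equation}\label{eq_kappa}
 \kappa_D(k)=D^{-5}\sum_{r\in\cl F_D}\be(-rk)\quad\mbox{if }D^5<k\leq2D^5,\qquad\kappa_D(k)=0\quad\mbox{otherwise.}
\end{equation}
Note that $\|\kappa_D\|_1\leq|\cl F_D|\leq D^2$.

\begin{proposition}\label{p_nil}
There is an absolute constant $C$ such that, for all sufficiently large $D$ and all $N\geq D^{32}$, the measure
\[
 f_D=u_{D^9}(x)*u_{D^9}(w)*\Big(\delta_e-\sum_k\kappa_D(k)\delta_{z^k}\Big)*u_D(y)
\]
satisfies $\|f_D\|_{[N]}\leq CD^{-1/2}$.
\end{proposition}
\begin{proof}
We first estimate $\widehat{\kappa_D}(\theta)=\sum_k\kappa_D(k)\be(k\theta)=\sum_{r\in\cl F_D}h(\theta-r)$, where $h(\theta)$ is the mean of $\be(k\theta)$ over $D^5<k\leq2D^5$. We have
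\[
 |h(\theta)|\leq\min\big\{1,(2D^5\|\theta\|_\TT)^{-1}\big\}\quad\mbox{and}\quad|1-h(\theta)|\leq4\pi D^5\|\theta\|_\TT .
\]
The points of $\cl F_D$ are $D^{-2}$-separated. So at most one of them is at distance less than $D^{-2}/2$ from $\theta$, and the others contribute at most $1/D$ in total. It follows that $|1-\widehat{\kappa_D}|\leq3$, and that
\begin{equation}\label{eq_major}
 |1-\widehat{\kappa_D}(\theta)|\leq27/D\quad\mbox{whenever }\|k\theta\|_\TT\leq2D^{-6}\mbox{ for some }0<|k|\leq D .
\end{equation}

Write $f_D=\psi*u_D(y)$, where $\psi$ is supported on $\langle x,z,w\rangle=\Z^3$. The Fourier transform of $\psi$ is
\[
 \widehat\psi(\theta_1,\theta_2,\theta_3)=d(\theta_1)\big(1-\widehat{\kappa_D}(\theta_2)\big)d(\theta_3),\quad\mbox{where }|d(\theta)|\leq\min\big\{1,(2D^9\|\theta\|_\TT)^{-1}\big\}.
\]
By \eqref{eq_Lambda}, for $0<|k|<D$,
\[
 \|\lambda(\psi)\lambda(y^k)\lambda(\psi)^*\|=\sup_{\theta\in\TT^3}\big|\widehat\psi(\theta_1,\theta_2,\theta_3)\,\widehat\psi(\theta_1+k\theta_2+k^2\theta_3,\theta_2+2k\theta_3,\theta_3)\big| .
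\]
If one of $\theta_1$, $\theta_3$ and $\theta_1+k\theta_2+k^2\theta_3$ is at distance more than $D^{-8}$ from $0$, the product on the right is at most $9/D$. Otherwise $\|k\theta_2\|_\TT\leq2D^{-6}$ and, by \eqref{eq_major}, the product is at most $81/D$. Therefore
\[
 \|\lambda(f_D)\|^2\leq D^{-2}\sum_{k,l=1}^D\|\lambda(\psi)\lambda(y^{k-l})\lambda(\psi)^*\|\leq90/D .
\]

For $m\in\NN$, let
\[
 F_m=\{y^kx^iz^jw^l : |k|\leq mD,\ |i|\leq mD^9,\ |j|\leq mD^{10},\ |l|\leq mD^{11}\}.
\]
It follows from \eqref{eq_Lambda} that $F_1\cdot\supp f_D\subseteq F_8$. Moreover, $|F_8|\leq8^4|F_1|$, and $|F_8|\leq17^4D^{31}\leq N$ when $D$ is large. For $\nph\in\fr S_N(\Lambda)$ we have
\[
 \ip{f_D}{\nph}=\frac1{|F_1|}\sum_{g\in F_1,\,g'\in F_8}f_D(g^{-1}g')\nph(g^{-1}g').
\]
The matrix $(f_D(g^{-1}g'))_{g,g'}$ is a corner of a right convolution operator of norm $\|\lambda(f_D)\|$. Applying Definition \ref{d_local} to this matrix and to vectors with entries equal to $1$ (all padded with zeros), we obtain $|\ip{f_D}{\nph}|\leq(|F_8|/|F_1|)^{1/2}\|\lambda(f_D)\|\leq640D^{-1/2}$.
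\end{proof}


\section{Almost invariant measures on simple Lie groups}\label{s_lie}

\noindent
In this section $S$ is a connected simple Lie group with trivial centre and real rank at least two, and $\fr s$ is its Lie algebra. We view $S$ as a group of operators on $\fr s$ and set $|g|=\log\max\{\|g\|,\|g^{-1}\|\}$. If $X\in\fr s$ is non-zero and nilpotent then $\log|t|-C\leq|\exp tX|\leq C\log(2+|t|)$ for some constant $C$.

We work with two integer parameters $n\geq N$, and with measures that depend on $n$ but not on $N$. We write
\[
 \mu\sim\mu'\quad\mbox{if }\|\mu-\mu'\|\leq C\ee^{-\varepsilon n},\qquad\qquad
 \mu\approx\mu'\quad\mbox{if }\|\mu-\mu'\|_{[N]}\leq CN^{-1/64}.
\]
Here $C,\varepsilon>0$ may depend on fixed data (the group, chosen elements of $\fr s$, and exponents), but not on $n$, $N$, or any variable ranging over a stated set. Both relations are preserved by averaging and by convolution with probability measures, and $\mu\sim\mu'$ implies $\mu\approx\mu'$. We will only chain a bounded number of them. When proving that $\mu\approx\mu'$ for probability measures, we may assume that $N$ is large. It is essential that $n$ may be arbitrarily large compared with $N$.

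For $X\in\fr s$ and $a>0$, let $\sigma_X^a$ be the image under $t\mapsto\exp tX$ of the uniform probability measure on $[-\ee^{an},\ee^{an}]$. We say that a probability measure $\mu$ \emph{absorbs $X$ up to $a$} on the right if $\mu*\delta_{\exp tX}\sim\mu$ for $|t|\leq\ee^{an}$, and similarly on the left. Clearly, $\sigma_X^a$ absorbs $X$ on both sides up to any $a'<a$.

A quadruple $(X,Y,Z,W)$ of elements of $\fr s$, some of which may be zero, will be called a \emph{chain} if $[Y,X]=Z$, $[Y,Z]=W$, and the remaining four pairs commute.

\begin{lemma}\label{l_ins}
Let $(X,Y,Z,W)$ be a chain and $a,b,c>0$ be such that $c<a+b$. Let $\mu$ and $\mu'$ be probability measures such that $\mu$ absorbs $X$ up to $a$ on the right and $\mu'$ absorbs $Y$ up to $b$ on the left. Assume that $W$ is absorbed up to $a+2b$, either by $\mu$ on the right or by $\mu'$ on the left. Then
\[
 \mu*\delta_{\exp tZ}*\mu'\approx\mu*\mu',\quad|t|\leq\ee^{cn}.
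\]
\end{lemma}
\begin{proof}
Let $D=\lfloor N^{1/32}\rfloor$. Choose $\delta>0$ with $c<a+b-2\delta$, and set $U=\ee^{(a-\delta)n}$ and $v=\ee^{(b-\delta)n}$. For $u\in[U,2U]$, the assignment
\[
 x\mapsto\exp uX,\qquad y\mapsto\exp vY,\qquad z\mapsto\exp uvZ,\qquad w\mapsto\exp\tfrac12uv^2W
\]
respects \eqref{eq_Lambda} and so defines a homomorphism $\Lambda\to S$. Convolve the image of $f_D$ with $\mu$ on the left and with $\mu'$ on the right. Since $2D^9\leq\ee^{\delta n}$ for large $N$, and $w$ is central in $\Lambda$, the images of the factors $u_{D^9}(x)$, $u_D(y)$ and $u_{D^9}(w)$ are absorbed. The resulting error is exponentially small in $n$, as $\|\kappa_D\|_1\leq n$. By Proposition \ref{p_nil},
\[
 \mu*\mu'\approx\mu*\Big(\sum_k\kappa_D(k)\delta_{\exp kuvZ}\Big)*\mu',\quad u\in[U,2U].
\]
We average this relation over $u$. The measure in brackets becomes $\sum_k\kappa_D(k)\zeta_k$, where $\zeta_k$ is the image under $t\mapsto\exp tZ$ of the uniform probability measure on $[kUv,2kUv]$. We have $\|\zeta_{k+1}-\zeta_k\|\leq4/k$. If $r\in\cl F_D$ is non-zero then the partial sums of $\sum_k\be(-rk)$ are bounded by $D$, and summation by parts gives
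\[
 \Big\|\sum_{D^5<k\leq2D^5}\be(-rk)\zeta_k\Big\|\leq5D .
\]
The non-zero elements of $\cl F_D$ in \eqref{eq_kappa} thus contribute a measure of norm at most $5D^{-2}$. Letting $\zeta$ be the mean of the measures $\zeta_k$, $D^5<k\leq2D^5$, we conclude that
\[
 \mu*\mu'\approx\mu*\zeta*\mu'.
\]
Since $Z$ commutes with $X$ and $W$, the same relation holds, uniformly in $t$, with $\mu*\delta_{\exp tZ}$ in place of $\mu$. Finally, $\delta_{\exp tZ}*\zeta\sim\zeta$ for $|t|\leq\ee^{cn}$, because $Uv=\ee^{(a+b-2\delta)n}$. The claim follows.
\end{proof}

Recall that $(E,H,F)$ is an $\fr{sl}_2$-triple if $H\neq0$, $[H,E]=2E$, $[H,F]=-2F$ and $[E,F]=H$.

\begin{lemma}\label{l_sl2}
There exist an $\fr{sl}_2$-triple $(E,H,F)$ in $\fr s$, a constant $R$, and probability measures $m_n^0$ supported in $\{g\in S : |g|\leq Rn\}$, such that
\[
 \delta_{\exp tE}*m_n^0\approx m_n^0\quad\mbox{and}\quad\delta_{\exp tF}*m^0_n\approx m^0_n,\quad|t|\leq\ee^{n/2}.
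\]
\end{lemma}
\begin{proof}
The Lie algebra $\fr s$ contains a copy of $\fr{sl}_3(\R)$ or of $\fr{sp}_4(\R)$ \cite[I.1.6]{Mar}. Choose root vectors of this subalgebra for the following roots.
\[
\begin{array}{l|cccc}
 & E & V_1 & V_2 & V_3\\ \hline
 \fr{sl}_3(\R) & \epsilon_2-\epsilon_1 & \epsilon_1-\epsilon_3 & \epsilon_2-\epsilon_3 & \\
 \fr{sp}_4(\R) & \epsilon_2-\epsilon_1 & 2\epsilon_1 & \epsilon_1+\epsilon_2 & 2\epsilon_2
\end{array}
\]
Let $F$ and $V_i'$ be root vectors for the roots opposite to those of $E$ and $V_i$, with $(E,[E,F],F)$ an $\fr{sl}_2$-triple. In the case of $\fr{sl}_3(\R)$, set $V_3=V_3'=0$. The $V_i$ commute with each other, and so do the $V_i'$. Let
\[
 \rho=\sigma^1_{V_1}*\sigma^1_{V_2}*\sigma^1_{V_3},\qquad\rho'=\sigma^{12}_{V'_1}*\sigma^{12}_{V'_2}*\sigma^{12}_{V'_3},\qquad m_n^0=\rho*\rho'.
\]
The quadruples below are chains after their entries have been multiplied by fixed non-zero scalars. Such scalars play no role, because all the inequalities between exponents that we use are strict.

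We apply Lemma \ref{l_ins} three times. First, use the chain $(V_2,V_1',E,0)$ in the case of $\fr{sl}_3(\R)$, and the chain $(V_3,V_2',E,V_1')$ in the case of $\fr{sp}_4(\R)$, with $(a,b,c)=(\frac12,5,5)$. As $a+2b<12$, we obtain
\[
 m_n^0\approx\rho*\sigma_E^5*\rho'.
\]
The measure $\sigma_E^5*\rho'$ absorbs $E$ on the left up to any $b<5$. The chain $(V_2,E,V_3,0)$, with $(a,b,c)=(\frac12,4,4)$, therefore gives
\[
 m_n^0\approx\rho*\sigma_{V_3}^4*\sigma_E^5*\rho'.
\]
Finally, use the chain $(V_1,E,V_2,V_3)$ with $(a,b,c)=(\frac34,\frac32,2)$; here $V_3$ is absorbed by $\rho*\sigma^4_{V_3}$, since $a+2b<4$. We obtain
\[
 m_n^0\approx\rho*\sigma_{V_3}^4*\sigma^2_{V_2}*\sigma_E^5*\rho'\sim\tilde\rho*\sigma_E^5*\rho',\quad\mbox{where }\tilde\rho=\sigma^1_{V_1}*\sigma^2_{V_2}*\sigma^4_{V_3}.
\]
In the coordinates given by $V_1,V_2,V_3$, conjugation by $\exp tE$ has the form
\[
 (t_1,t_2,t_3)\mapsto(t_1,\ t_2+c_1tt_1,\ t_3+c_2tt_2+c_3t^2t_1)
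\]
for some constants $c_i$. Hence $\delta_{\exp tE}*\tilde\rho\sim\tilde\rho*\delta_{\exp tE}$ for $|t|\leq\ee^{n/2}$. The last factor is absorbed by $\sigma_E^5$, and the statement for $E$ follows.

The reflection that exchanges $\epsilon_1$ and $\epsilon_2$ exchanges the roots of $E$ and $F$, and permutes the roots of the $V_i$ and those of the $V_i'$. The same argument thus applies to $F$.
\end{proof}

If $(E,H,F)$ is an $\fr{sl}_2$-triple in $\fr s$ then, as $S$ is linear, a computation in $\SL_2(\R)$ shows that
\begin{equation}\label{eq_sl2}
 \exp rH=\exp(-\ee^{-r}F)\,\exp((\ee^r-1)E)\,\exp(F)\,\exp((\ee^{-r}-1)E),\quad r\geq0 .
\end{equation}
Fix a Cartan decomposition $S=K\exp(\fr a)K$. Let $\Sigma$ be the restricted root system, which is irreducible, and let $\fr s_\alpha$, $\alpha\in\Sigma$, be the root spaces. For each $\alpha\in\Sigma$, fix an $\fr{sl}_2$-triple $(E_\alpha,H_\alpha,F_\alpha)$ with $E_\alpha\in\fr s_\alpha$, $F_\alpha\in\fr s_{-\alpha}$ and $H_\alpha\in\fr a$. Let $\cl E$ be a finite set of non-zero root vectors that contains all $E_\alpha$ and $F_\alpha$, as well as a basis of each root space.

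\begin{lemma}\label{l_gen}
The following statements hold.
\begin{enumerate}[(i)]
\item There exist $k\in\NN$ and $R_0>0$ such that, for $r\geq1$, every $g\in S$ with $|g|\leq r$ is a product of $k$ elements of the form $\exp tX$, where $X\in\cl E$ and $|t|\leq\ee^{R_0r}$.
\item The graph on $\cl E$ in which commuting elements are joined by an edge is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The set $\cl E$ generates $\fr s$, so the corresponding one-parameter subgroups generate $S$. By Baire's theorem, the elements of $K$ are products of a bounded number of elements $\exp tX$ with $X\in\cl E$ and $t$ bounded. If $g\in K\exp(H)K$, where $H\in\fr a$, then $\|H\|\leq C(1+|g|)$. As the $H_\alpha$ span $\fr a$, it remains to apply \eqref{eq_sl2}.

(ii) For any choice of positive roots, the highest root space commutes with all positive root spaces. Thus the elements of $\cl E$ with positive roots lie in one component. Since the rank is at least two, the positive systems of two adjacent Weyl chambers have a root in common. Any two chambers are connected through a sequence of adjacent ones, and the claim follows.
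\end{proof}

We fix a smooth, compactly supported probability density $\chi$ on $S$. Note that $\|\delta_{\exp Y}*\chi-\chi\|\leq C\|Y\|$ for $Y\in\fr s$.

\begin{theorem}\label{th_lie}
There exist compactly supported probability measures $m_n$, $n\in\NN$, on $S$ such that, for every fixed $R\geq1$,
\begin{enumerate}[(i)]
\item $\delta_g*m_n\approx m_n$ for $|g|\leq Rn$;
\item $m_{n'}\approx m_n$ for $n\leq n'\leq Rn$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $(E,H,F)$ and $m_n^0$ be as in Lemma \ref{l_sl2}. After a conjugation, we may assume that $H\in\fr a$. Set $m_n^1=m_n^0*\chi$. We first prove (i) for $m_n^1$, by a quantitative version of Mautner's argument.

Call a sequence $(B_n)_n$ of subsets of $S$ \emph{admissible} if $\delta_g*m_n^1\approx m_n^1$ for $g\in B_n$. Inverses, finite unions and finite products of admissible sequences are admissible. Call $H'\in\fr a$ \emph{good} if the sequence $\{\exp rH' : |r|\leq Rn\}$ is admissible for every $R$. Call $X\in\cl E$ \emph{good} if the sequence $\{\exp tX : |t|\leq\ee^{Rn}\}$ is admissible for every $R$.

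By Lemma \ref{l_sl2} and \eqref{eq_sl2}, the sequence $\{\exp rH : |r|\leq n/2\}$ is admissible; taking powers, we see that $H$ is good. Next, we have
\[
 \delta_{\exp tX}*\delta_h*\chi=\delta_h*\delta_{\exp(t\Ad(h^{-1})X)}*\chi,
\]
and $|h|$ is at most a constant multiple of $n$ on the support of $m_n^0$. Hence there exists $R_1$ such that $\{\exp tX : X\in\cl E,\ |t|\leq\ee^{-R_1n}\}$ is admissible.

Suppose that $H'\in\fr a$ is good and $\alpha(H')\neq0$. The identity
\[
 \exp tX=\exp(rH')\exp\big(t\ee^{-r\alpha(H')}X\big)\exp(-rH'),\quad X\in\fr s_\alpha,
\]
and its analogue for $-\alpha$ show that all elements of $\cl E\cap(\fr s_\alpha\cup\fr s_{-\alpha})$ are good. By \eqref{eq_sl2}, $H_\alpha$ is then good as well. Starting from $H$, and using the irreducibility of $\Sigma$, we conclude that all elements of $\cl E$ are good. By Lemma \ref{l_gen} (i), the sequence $\{g : |g|\leq Rn\}$ is admissible for every $R$.

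Now let $m_n=m_n^1*\check m_n^1$. Then (i) holds and, since $\check m_n=m_n$, we also have $m_n*\delta_g\approx m_n$ for $|g|\leq Rn$. The measure $m_n$ is supported in $\{g : |g|\leq R'n\}$ for some constant $R'$. For $n\leq n'\leq Rn$, it follows that $m_n\approx m_{n'}*m_n\approx m_{n'}$.
\end{proof}


\section{Transference to lattices}\label{s_lat}

\noindent
Let $S$ be as in Section \ref{s_lie}. Let $S'$ be a connected semisimple Lie group, possibly trivial, with trivial centre and no compact factors; we view it as a matrix group through its adjoint representation. Let $\Gamma$ be an irreducible lattice in $G=S\times S'$, and write $\gamma=(\gamma_S,\gamma_{S'})$ for its elements. The projection of $\Gamma$ to $S'$ is dense, so $S$ acts ergodically on $\Gamma\backslash G$. Measures on $S$ will be regarded as measures on $G$.

Fix a Borel fundamental domain $\Omega$ for $\Gamma\backslash G$, and normalise Haar measure so that $\Omega$ has measure one. For $u\in G$, let $[u]$ be the element of $\Gamma$ such that $u\in[u]\Omega$; thus $[\gamma u]=\gamma[u]$ for $\gamma\in\Gamma$. We write $[\mu]$ for the image of a measure $\mu$ on $G$ under this map. For a probability density $\beta$ on $G$, let $\bar\beta(u)=\sum_{\gamma\in\Gamma}\beta(\gamma u)$, viewed as a function on $\Gamma\backslash G$. The next lemma is a weighted, local form of the induction of Herz-Schur multipliers from \cite{H16}.

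\begin{lemma}\label{l_ind}
If $\beta$ is a probability density on $G$ with $\bar\beta\in L^2(\Gamma\backslash G)$, and $\mu$ is a measure on $G$, then $\|[\beta*\mu]\|_{[N]}\leq\|\bar\beta\|_2\|\mu\|_{[N]}$.
\end{lemma}
\begin{proof}
Let $\nph\in\fr S_N(\Gamma)$ and $\psi(g)=\int_G\beta(u)\nph([ug])\,du$. Then $\psi$ is continuous and $\ip{[\beta*\mu]}{\nph}=\ip{\mu}{\psi}$, so it suffices to show that $\psi\in\|\bar\beta\|_2\,\fr S_N(G)$. For $y_i,z_j\in G$,
\[
 \psi(y_i^{-1}z_j)=\int_G\beta(uy_i)\nph([uz_j])\,du=\int_\Omega\sum_{\gamma\in\Gamma}\beta(\gamma uy_i)\nph(\gamma[uz_j])\,du .
\]
For fixed $u$, the integrand equals $\bar\beta(uy_i)\,\mathbb E\,\nph(\gamma_i[uz_j])$, where $\gamma_1,\dots,\gamma_N$ are independent random elements of $\Gamma$ and the law of $\gamma_i$ is proportional to $\gamma\mapsto\beta(\gamma uy_i)$ (it is arbitrary if $\bar\beta(uy_i)=0$). Therefore
\[
 \Big|\sum_{i,j}c_{i,j}\xi_i\eta_j\psi(y_i^{-1}z_j)\Big|\leq\|c\|\,\|\eta\|_2\int_\Omega\Big(\sum_i|\xi_i|^2\bar\beta(uy_i)^2\Big)^{1/2}du\leq\|c\|\,\|\eta\|_2\|\xi\|_2\|\bar\beta\|_2 . \qedhere
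\]
\end{proof}

We will use the exponential decay of matrix coefficients in the following form (see \cite{Cow} and \cite[Section 3]{KS}). There exist $C,\varepsilon>0$ and $\ell\in\NN$ such that, for every unitary representation $\pi$ of $S$ without non-zero invariant vectors and every smooth vector $f$,
\begin{equation}\label{eq_decay}
 |\ip{\pi(g)f}{f}|\leq C\ee^{-\varepsilon|g|}\,\|f\|_{W^\ell}^2,\quad g\in S .
\end{equation}
Here $\|f\|_{W^\ell}$ is the largest norm of a derivative of $f$, of order at most $\ell$, along a fixed basis of $\fr s$.

Fix a smooth, compactly supported probability density $\chi'$ on $S'$. Let $\beta_0=\chi\times\chi'$ and
\[
 \mu_n=[\beta_0*m_n],
\]
where $m_n$ is given by Theorem \ref{th_lie}. Lemma \ref{l_ind} directly controls only translations by typical elements of $\Gamma$. In order to reach individual elements of length $n$, without an error proportional to $n$, we use the assumption on the rank a second time.

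\begin{theorem}\label{th_lat}
The probability measures $\mu_n$ on $\Gamma$ have the following properties:
\begin{enumerate}[(i)]
\item $\delta_\gamma*\mu_n\approx\mu_n$ for all $\gamma\in\Gamma$ with $|\gamma_S|\leq n$ and $\|\gamma_{S'}-1\|\leq1/N$;
\item for every fixed $R\geq 1$, $\mu_{n'}\approx\mu_n$ whenever $n\leq n'\leq Rn$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\bar\beta_0$ is bounded, (ii) follows from Lemma \ref{l_ind} and Theorem \ref{th_lie} (ii).

We turn to (i). For a probability density $\beta$ on $G$, let $J(\beta)=[\beta*m_n]$. Call $\beta$ \emph{spread} if $\|\bar\beta\|_2\leq1+\|\bar\beta_0\|_2$. By Lemma \ref{l_ind} and Theorem \ref{th_lie} (i), for every fixed $a>0$,
\begin{equation}\label{eq_spread}
 J(\beta*\sigma_X^a)\approx J(\beta)\quad\mbox{whenever $\beta$ is spread and }X\in\cl E .
\end{equation}

Let $\chi_n$ be a smooth probability density on $S$ supported in $\{\exp Y : \|Y\|\leq\ee^{-2n}\}$, whose derivatives of order at most $\ell$ are bounded by $\ee^{Cn}$, and set $\beta_n=\chi_n\times\chi'$. By Lemma \ref{l_gen} (i), every $h\in S$ with $|h|\leq2n$ can be written as
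\begin{equation}\label{eq_word}
 h=h_1\cdots h_k,\qquad h_i=\exp t_iX_i,\quad X_i\in\cl E,\quad|t_i|\leq\ee^{2R_0n}.
\end{equation}
There is a constant $R_2$ such that all partial products in \eqref{eq_word} have length at most $R_2n$.

Let $g\in S$ satisfy $|g|\leq R_2n$. The function $f=\overline{\beta_n*\delta_g}-1$ has mean zero on $\Gamma\backslash G$, and $\|f\|_{W^\ell}\leq\ee^{R_3n}$ for some constant $R_3$. We apply \eqref{eq_decay} to the representation of $S$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$, assuming, as we may, that $\varepsilon\leq1/2$. For $X\in\cl E$, and $t,t'$ independent and uniform in $[-\ee^{an},\ee^{an}]$, we obtain
\[
 \big\|\overline{\beta_n*\delta_g*\sigma_X^a}-1\big\|_2^2\leq C\ee^{2R_3n}\,\mathbb E\,|t-t'|^{-\varepsilon}\leq C'\ee^{(2R_3-\varepsilon a)n}.
\]
Fix $a>\max\{2R_0,2R_3/\varepsilon\}$ and write $\sigma_X=\sigma_X^a$. For large $n$, all the densities $\beta_n*\delta_g*\sigma_X$ with $|g|\leq R_2n$ and $X\in\cl E$ are then spread.

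If $X,X'\in\cl E$ commute then \eqref{eq_spread} gives
\[
 J(\beta_n*\delta_g*\sigma_X)\approx J(\beta_n*\delta_g*\sigma_X*\sigma_{X'})=J(\beta_n*\delta_g*\sigma_{X'}*\sigma_X)\approx J(\beta_n*\delta_g*\sigma_{X'}).
\]
By Lemma \ref{l_gen} (ii), the first and the last term are related by $\approx$ for all $X,X'\in\cl E$. Fix $X_0\in\cl E$. In the notation of \eqref{eq_word}, $\sigma_{X_i}$ absorbs $h_i$, and so
\[
\begin{split}
 J(\beta_n*\delta_{h_1\cdots h_i}*\sigma_{X_0})&\approx J(\beta_n*\delta_{h_1\cdots h_i}*\sigma_{X_i})\\
 &\sim J(\beta_n*\delta_{h_1\cdots h_{i-1}}*\sigma_{X_i})\approx J(\beta_n*\delta_{h_1\cdots h_{i-1}}*\sigma_{X_0}).
\end{split}
\]
After $k$ steps, we arrive at
\begin{equation}\label{eq_point}
 J(\beta_n*\delta_h*\sigma_{X_0})\approx J(\beta_n*\sigma_{X_0}),\quad|h|\leq2n .
\end{equation}

Now let $\gamma$ be as in (i). Since $\|\Ad\gamma_S^{-1}\|\leq\ee^n$, we have $\chi_n*\delta_{\gamma_S}*\chi\sim\delta_{\gamma_S}*\chi$. Moreover, $\|\delta_{\gamma_{S'}}*\chi'-\chi'\|\leq C/N$. Thus
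\[
 \|\beta_n*(\delta_{\gamma_S}*\chi)-\delta_\gamma*\beta_0\|\leq C/N .
\]
The density $\delta_\gamma*\beta_0$ is spread, as it has the same periodisation as $\beta_0$. Using \eqref{eq_spread}, and averaging \eqref{eq_point} over $h$ with respect to $\delta_{\gamma_S}*\chi$, we obtain
\[
\begin{split}
 \delta_\gamma*\mu_n=J(\delta_\gamma*\beta_0)&\approx J(\delta_\gamma*\beta_0*\sigma_{X_0})\\
 &\approx J(\beta_n*(\delta_{\gamma_S}*\chi)*\sigma_{X_0})\approx J(\beta_n*\sigma_{X_0}).
\end{split}
\]
The last term does not depend on $\gamma$, and comparison with $\gamma=e$ proves (i).
\end{proof}

\begin{lemma}\label{l_free}
For every sufficiently large $N$ there is a free pair $(s_1,s_2)$ in $\Gamma$ such that $|\gamma_S|\leq N^3$ and $\|\gamma_{S'}-1\|\leq1/N$ for all $\gamma$ in the support of $\omega_N(s_1,s_2)$.
\end{lemma}
\begin{proof}
The elements of the support are positive words of length at most $4N$ in $s_1$ and $s_2$. If $S'$ is trivial, any fixed free pair will do, and one exists by the Tits alternative \cite{Tits}.

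Suppose that $S'$ is non-trivial. By a theorem of Breuillard and Gelander \cite{BG}, every dense subgroup of a connected semisimple Lie group contains a dense free subgroup. Two non-commuting elements of a free group form a free pair. Hence $\Gamma$ contains a free pair $(g_0,g_1)$ whose $S'$-components are within $1/10$ of the identity matrix.

Let $g_{k+1}=g_0g_kg_0^{-1}g_k^{-1}$, $k\geq1$. If $g_k\neq e$ then $g_k\notin\langle g_0\rangle$, as one sees in the abelianisation of $\langle g_0,g_1\rangle$, and so $g_{k+1}\neq e$. Thus no $g_k$ commutes with $g_0$. Since centralisers in a free group are malnormal, $s_1=g_0g_kg_0^{-1}$ and $s_2=g_k$ form a free pair. Their lengths as words in $g_0,g_1$ are at most $C2^k$. The inequality
\[
 \|ABA^{-1}B^{-1}-1\|\leq2\|A^{-1}\|\,\|B^{-1}\|\,\|A-1\|\,\|B-1\|
\]
shows, by induction, that the $S'$-component of $g_k$ is within $4^{-k}$ of the identity; that of $s_1$ is then within $2\cdot4^{-k}$. Choose $k$ with $4N\leq2^k<8N$. For $\gamma$ in the support of $\omega_N(s_1,s_2)$, we have $|\gamma_S|\leq CN^2$ and
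\[
 \|\gamma_{S'}-1\|\leq(1+2\cdot4^{-k})^{4N}-1\leq16N4^{-k}\leq1/N. \qedhere
\]
\end{proof}

We summarise what will be needed in the next section.

\begin{corollary}\label{c_seq}
Let $\Gamma$ be a higher rank lattice. There exist $C>0$ and, for all sufficiently large $j$, probability measures $\nu_j$ on $\Gamma$ such that
\begin{enumerate}[(i)]
\item $\nu_j=\omega_{2^j}(s_1,s_2)*\mu$ for some free pair $(s_1,s_2)$ and some probability measure $\mu$, both depending on $j$;
\item $\|\nu_{j+1}-\nu_j\|_{[2^j]}\leq C2^{-j/64}$.
\end{enumerate}
\end{corollary}
\begin{proof}
It suffices to find the measures on a subgroup of $\Gamma$. By Selberg's lemma, we may assume that $\Gamma$ is torsion-free. It then embeds as a lattice in the quotient of the ambient group by its largest compact normal subgroup, and has a finite index subgroup which is a product of irreducible lattices \cite[Theorem 5.22]{Rag}. One of these is of the type considered in this section.

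Let $\nu_j=\omega_{2^j}(s_1,s_2)*\mu_{8^j}$, where $(s_1,s_2)$ is given by Lemma \ref{l_free} for $N=2^j$. Theorem \ref{th_lat}, with $N=2^j$, yields $\nu_j\approx\mu_{8^j}\approx\mu_{8^{j+1}}\approx\nu_{j+1}$.
\end{proof}


\section{The approximation property}\label{s_ap}

\noindent
We can now prove the main result of the paper.

\begin{theorem}\label{th_main}
Let $\Gamma$ be a discrete group that contains the direct product of two higher rank lattices. Let $64<p\leq\infty$ and $1/p+1/q=1$. Then
\begin{enumerate}[(i)]
\item the inclusion $\iota:C^*_r(\Gamma)\to L^p(\widehat\Gamma)$ is not a limit of bounded finite rank maps for the topology of uniform convergence on compact sets;
\item $L^q(\widehat\Gamma)$ does not have the approximation property.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Gamma_1\times\Gamma_2\subseteq\Gamma$ be the given product, and let $\nu_j$ and $\nu_j'$ be the measures on $\Gamma_1$ and $\Gamma_2$ provided by Corollary \ref{c_seq}. Set
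\[
 u_j=\sum_{g\in\Gamma_1\times\Gamma_2}(\nu_j\times\nu_j')(g)\,\lambda(g)\otimes\lambda(g)^*\ \in\ C^*_r(\Gamma)\hat\otimes L^q(\widehat\Gamma).
\]
The dual of this projective tensor product is the space of bounded linear maps $T:C^*_r(\Gamma)\to L^p(\widehat\Gamma)$, and $\ip{u_j}{T}=\ip{\nu_j\times\nu_j'}{\nph_T}$. We have
\[
 \nu_{j+1}\times\nu'_{j+1}-\nu_j\times\nu_j'=(\nu_{j+1}-\nu_j)\times\nu_j'+\nu_{j+1}\times(\nu'_{j+1}-\nu'_j).
\]
Apply Proposition \ref{p_amp} to the first summand with $N=2^j$, and to the second with $N=2^{j+1}$ and the roles of $\Gamma_1$ and $\Gamma_2$ exchanged. By Corollary \ref{c_seq} and \eqref{eq_basic},
\[
 \|u_{j+1}-u_j\|\leq C\,2^{j/p}\,2^{-j/64}.
\]
As $p>64$, the sequence $(u_j)_j$ converges to an element $u$.

Since $\nph_\iota=1$, we have $\ip{u}{\iota}=1$. Let $T=\rho(\cdot)v$ be a map of rank one, where $\rho\in C^*_r(\Gamma)^*$ and $v\in L^p(\widehat\Gamma)\subseteq L^2(\widehat\Gamma)$. Then $\nph_T(g)=\rho(\lambda(g))\tau(v\lambda(g)^*)$ belongs to $\ell^2(\Gamma)$. The measure $\omega_N(s_1,s_2)$ gives mass at most $N^{-2}$ to each point, so $\nu_j\times\nu_j'\to0$ uniformly, and hence in $\ell^2(\Gamma)$. It follows that $\ip{u}{T}=0$ for every bounded finite rank map $T$.

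(i) Write $u=\sum_kx_k\otimes v_k$, where $\|x_k\|\to0$ and $\sum_k\|v_k\|_q<\infty$. For every bounded finite rank map $T$,
\[
 1=\ip{u}{\iota-T}\leq\sup_k\|x_k-T(x_k)\|_p\,\sum_k\|v_k\|_q .
\]
Thus $\iota$ cannot be approximated on the compact set $\{x_k : k\in\NN\}\cup\{0\}$.

(ii) Write instead $u=\sum_kx_k\otimes v_k$ with $\sum_k\|x_k\|<\infty$ and $\|v_k\|_q\to0$. If $R$ is a bounded finite rank map on $L^q(\widehat\Gamma)$ then
\[
 1=\ip{u}{\iota-R^*\iota}\leq\sup_k\|v_k-R(v_k)\|_q\,\sum_k\|x_k\|. \qedhere
\]
\end{proof}

\begin{corollary}\label{c_spaces}
Let $\Gamma$ be as in Theorem \ref{th_main}. None of the following Banach spaces has the approximation property:
\begin{enumerate}[(i)]
\item $C^*_r(\Gamma)$ and $A(\Gamma)$;
\item $L^p(\widehat\Gamma)$, for $p>64$ and for $1\leq p<64/63$;
\item $A\rtimes_{\alpha,r}\Gamma$, for any $C^*$-dynamical system $(A,\Gamma,\alpha)$ in which $A$ is unital and has an $\alpha$-invariant state.
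\end{enumerate}
\end{corollary}
\begin{proof}
A map that factors through a space with the approximation property is a limit of finite rank maps, uniformly on compact sets. Thus (i) and (ii) follow from Theorem \ref{th_main}. For (iii), let $\psi$ be an invariant state and set $F(g)(a)=\psi(a)1_A$ for $g\in\Gamma$, $a\in A$. By \cite[Theorem 2.8]{MSTT}, $F$ is a completely positive Herz-Schur $(A,\Gamma,\alpha)$-multiplier. The associated map is a projection of $A\rtimes_{\alpha,r}\Gamma$ onto the canonical copy of $C^*_r(\Gamma)$, and the approximation property passes to complemented subspaces.
\end{proof}

Recall that a finitely generated group $\Gamma$ has \emph{rapid decay} if there is a polynomial $P$ such that $\|\lambda(f)\|\leq P(r)\|f\|_2$ for every function $f$ supported in the ball of radius $r$.

\begin{corollary}\label{c_rd}
There exists a torsion-free, finitely presented {\rm CAT(0)} group with rapid decay whose reduced $C^*$-algebra does not have the approximation property.
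\end{corollary}
\begin{proof}
Let $\Gamma$ be a torsion-free cocompact lattice in $\SL_3(\R)$. It has rapid decay by Lafforgue's theorem \cite{Laf00}, and this property is preserved by direct products \cite{Jol}. The group $\Gamma\times\Gamma$ acts freely and cocompactly on a symmetric space of non-compact type, and Corollary \ref{c_spaces} applies to it.
\end{proof}

The next theorem shows that the dichotomy of \cite{CH,LdlS,HL} is visible in the Banach space structure of the tensor square.

\begin{theorem}\label{th_square}
Let $\Gamma$ be a lattice in a connected linear semisimple Lie group $G$. The following are equivalent:
\begin{enumerate}[(i)]
\item every simple factor of $G$ has real rank at most one;
\item $C^*_r(\Gamma)$ has the completely bounded approximation property;
\item the Banach space $C^*_r(\Gamma)\otimes C^*_r(\Gamma)$ has the approximation property;
\item the Banach space $A(\Gamma\times\Gamma)$ has the approximation property.
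\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) By \cite{CH,H16}, the groups $G$ and $\Gamma$ are weakly amenable, and weak amenability of $\Gamma$ is equivalent to (ii).

(ii)$\Rightarrow$(iii) and (ii)$\Rightarrow$(iv) The group $\Gamma\times\Gamma$ is weakly amenable. It thus has a bounded net of finitely supported Herz-Schur multipliers converging pointwise to $1$. These act as approximating maps on $C^*_r(\Gamma\times\Gamma)=C^*_r(\Gamma)\otimes C^*_r(\Gamma)$ and on $A(\Gamma\times\Gamma)$.

(iii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i) follow from Corollary \ref{c_spaces}.
\end{proof}

We finally consider lattices in simple groups. Let $\Gamma$ be a lattice in a connected linear simple Lie group $G$ of classical type and real rank at least six. We recall what is given by Margulis' arithmeticity theorem \cite[Chapter IX]{Mar} and the classification of classical groups \cite[Section 2.3]{PR}. There exist a number field $k$, an archimedean place $v$ of $k$, and a $k$-group $\mathbf G$ such that $\mathbf G(k_v)$ is locally isomorphic to $G$, the group $\mathbf G(k_w)$ is compact for all other archimedean places $w$, and $\Gamma$ and $\mathbf G(\cl O_k)$ have isomorphic subgroups of finite index. Moreover, $\mathbf G$ is $\SL(V)$ or $\SU(V,h)$, where $V$ is a vector space of dimension $m$ over a division algebra $\cl D$, and $h$ is a non-degenerate hermitian or skew-hermitian form. In types $B$, $C$ and $D$ only $\SU(V,h)$ occurs, and $\cl D$ is $k$ or a quaternion algebra over $k$. We say that $\Gamma$ is of \emph{division type} if $m=1$. In our range of ranks, such lattices exist only in groups of type $A$, and they are cocompact.

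\begin{theorem}\label{th_single}
Let $\Gamma$ be a lattice in a connected linear simple Lie group $G$. Assume that one of the following holds:
\begin{enumerate}[(i)]
\item $G$ has real rank at least six, and its Lie algebra is one of
\[
 \fr{so}(r,s),\quad\fr{so}_r(\CC),\quad\fr{so}^*(2r),\quad\fr{sp}_{2r}(\R),\quad\fr{sp}_{2r}(\CC),\quad\fr{sp}(r,s);
\]
\item $G$ has real rank at least nine and $\Gamma$ is not of division type.
\end{enumerate}
Then $\Gamma$ contains the direct product of two higher rank lattices. In particular, $C^*_r(\Gamma)$ and $A(\Gamma)$ do not have the approximation property.
\end{theorem}
\begin{proof}
The exceptional groups have real rank at most eight, so the description above applies in both cases. Consider a decomposition $V=V_1\oplus V_2$, orthogonal if $\mathbf G=\SU(V,h)$, and let $\mathbf G_i$ be the special linear or special unitary group of $V_i$. Then $\mathbf G_1\times\mathbf G_2\subseteq\mathbf G$. The groups $\mathbf G_i(k_w)$ are compact for archimedean $w\neq v$, so by the theorem of Borel and Harish-Chandra (see \cite[Chapter 4]{PR}), $\mathbf G_i(\cl O_k)$ is a lattice in $\mathbf G_i(k_v)$ whenever $\mathbf G_i$ is semisimple. After passing to subgroups of finite index, the product of these lattices embeds in $\Gamma$. It therefore suffices to choose $V_1$ so that both $\mathbf G_i(k_v)$ have simple Lie algebras of real rank at least two.

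Suppose first that $G$ is locally isomorphic to $\SL_r(\mathbb K)$, where $\mathbb K$ is $\R$, $\CC$ or $\mathbb H$. We are then in case (ii), so $r\geq10$ and $m\geq2$. Take any decomposition with $\dim V_1=\lfloor m/2\rfloor$, so that $\dim V_i\geq m/3$ for $i=1,2$. Then $\mathbf G_i(k_v)\cong\SL_{r_i}(\mathbb K)$ with $r_i=r\dim V_i/m>3$.

In the remaining cases, $\mathbf G=\SU(V,h)$ and $\cl D\otimes_kk_v\cong M_d(\mathbb K)$ for some $d\in\NN$ and $\mathbb K\in\{\R,\CC,\mathbb H\}$. Under Morita equivalence, $V\otimes_kk_v$ corresponds to a non-degenerate hermitian or skew-hermitian space $W$ of dimension $md$ over $\mathbb K$, whose Witt index is the real rank of $G$. Free submodules of rank $m_1$ correspond to subspaces of $W$ of dimension $m_1d$. The non-degenerate subspaces of a given isometry type form an open set, and $V^{m_1}$ is dense in $(V\otimes_kk_v)^{m_1}$. Hence the isometry type of any non-degenerate subspace $W_1\subseteq W$ whose dimension is divisible by $d$ is realised by some $V_1\subseteq V$. It is thus enough to find such a $W_1$ for which $W_1$ and $W_1^\perp$ have Witt index at least three.

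In case (i), we have $d\leq2$, and we let $W_1$ be the orthogonal sum of three hyperbolic planes. The only case left is that of $\SU(r,s)$, where $r\geq s\geq9$ and $m\geq2$. Let $l=\lfloor m/2\rfloor d$. Then $(r+s)/3\leq l\leq(r+s)/2$, and so $6\leq l\leq r$. We let $W_1$ have signature $(l-3,3)$; its orthogonal complement has signature $(r-l+3,s-3)$.
\end{proof}

\begin{remarks}
{\rm {\bf (i)} Corollary \ref{c_spaces} also applies to cocompact lattices in $\SL_r(\R)$ for every $r\geq6$. For instance, let $g\mapsto g^\dagger$ be the transpose composed with the automorphism $\sqrt[4]2\mapsto-\sqrt[4]2$. Then
\[
 \{g\in\SL_r(\Z[\sqrt[4]2]) : g^\dagger g=1\}
\]
is a cocompact lattice in $\SL_r(\R)$, and it contains the product of the corresponding lattices in $\SL_3(\R)$ and $\SL_{r-3}(\R)$.

\smallskip

\noindent {\bf (ii)} The spaces in Corollary \ref{c_spaces} have no Schauder basis. In addition, for the groups of Theorem \ref{th_main}, no sequence of finitely supported functions sums the Fourier series of all elements of $C^*_r(\Gamma)$, even if convergence is only required in $L^p(\widehat\Gamma)$ for some $p>64$. Indeed, by the uniform boundedness principle, such a sequence would converge to $\iota$ uniformly on compact sets. We have made no attempt to optimise the exponent $64$.

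\smallskip

\noindent {\bf (iii)} Our argument needs two commuting subgroups, each supplying the matrices that are used to test the other. It does not decide whether $C^*_r(\Gamma)$ has the approximation property when $\Gamma$ is of division type, or is a cocompact lattice in $\SL_3(\R)$. By Theorem \ref{th_square}, a positive answer for any such lattice would show that the approximation property is not preserved by minimal tensor products of $C^*$-algebras.}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{BG} E. Breuillard and T. Gelander, {\it On dense free subgroups of Lie groups}, J. Algebra {\bf 261} (2003), 448--467.

\bibitem{BN} J. Brodzki and G. A. Niblo, {\it Approximation properties for discrete groups}, in: $C^*$-algebras and elliptic theory, Birkh\"auser, 2006, 23--35.

\bibitem{Cow} M. Cowling, {\it Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. {\bf 739}, Springer, 1979, 132--178.

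\bibitem{CH} M. Cowling and U. Haagerup, {\it Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. {\bf 96} (1989), 507--549.

\bibitem{Enflo} P. Enflo, {\it A counterexample to the approximation problem in Banach spaces}, Acta Math. {\bf 130} (1973), 309--317.

\bibitem{Gro} A. Grothendieck, {\it Produits tensoriels topologiques et espaces nucl\'eaires}, Mem. Amer. Math. Soc. {\bf 16} (1955).

\bibitem{H79} U. Haagerup, {\it An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. {\bf 50} (1979), 279--293.

\bibitem{H16} U. Haagerup, {\it Group $C^*$-algebras without the completely bounded approximation property}, J. Lie Theory {\bf 26} (2016), 861--887.

\bibitem{HKL} U. Haagerup, S. Knudby and T. de Laat, {\it A complete characterization of connected Lie groups with the approximation property}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 927--946.

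\bibitem{HK} U. Haagerup and J. Kraus, {\it Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. {\bf 344} (1994), 667--699.

\bibitem{HL} U. Haagerup and T. de Laat, {\it Simple Lie groups without the approximation property}, Duke Math. J. {\bf 162} (2013), 925--964.

\bibitem{HP} U. Haagerup and G. Pisier, {\it Bounded linear operators between $C^*$-algebras}, Duke Math. J. {\bf 71} (1993), 889--925.

\bibitem{Jol} P. Jolissaint, {\it Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem{JV} P. Jolissaint and A. Valette, {\it Normes de Sobolev et convoluteurs born\'es sur $L^2(G)$}, Ann. Inst. Fourier {\bf 41} (1991), 797--822.

\bibitem{KS} A. Katok and R. J. Spatzier, {\it First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES {\bf 79} (1994), 131--156.

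\bibitem{LS} T. de Laat and M. de la Salle, {\it Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

\bibitem{Laf00} V. Lafforgue, {\it A proof of property (RD) for cocompact lattices of ${\rm SL}(3,\R)$ and ${\rm SL}(3,\CC)$}, J. Lie Theory {\bf 10} (2000), 255--267.

\bibitem{Laf08} V. Lafforgue, {\it Un renforcement de la propri\'et\'e (T)}, Duke Math. J. {\bf 143} (2008), 559--602.

\bibitem{LdlS} V. Lafforgue and M. de la Salle, {\it Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. {\bf 160} (2011), 71--116.

\bibitem{Mar} G. A. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MSTT} A. McKee, A. Skalski, I. G. Todorov and L. Turowska, {\it Positive Herz-Schur multipliers and approximation properties of crossed products}, Math. Proc. Cambridge Philos. Soc. {\bf 165} (2018), 511--532.

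\bibitem{Opp} I. Oppenheim, {\it Banach property (T) for ${\rm SL}_n(\Z)$ and its applications}, Invent. Math. {\bf 234} (2023), 893--930.

\bibitem{PR} V. Platonov and A. Rapinchuk, {\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Rag} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{dlS22} M. de la Salle, {\it Analysis on simple Lie groups and lattices}, Proceedings of the ICM 2022; arXiv:2204.12381.

\bibitem{dlS26} M. de la Salle, {\it Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{Sza} A. Szankowski, {\it $B(H)$ does not have the approximation property}, Acta Math. {\bf 147} (1981), 89--108.

\bibitem{Tits} J. Tits, {\it Free subgroups in linear groups}, J. Algebra {\bf 20} (1972), 250--270.

\end{thebibliography}

\end{document}
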